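# Lower bounds for moments of $L$-functions: the family of all elliptic curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The conjectures of Keating and Snaith [11], and of Conrey, Farmer, Keating, Rubinstein and Snaith [4], predict the size of every moment of the central values in a natural family of $L$-functions. Asymptotic formulae have been proved only for a few small moments. Rudnick and Soundararajan [16, 17] found a way to obtain lower bounds of the predicted order for higher moments, and their method was extended to real exponents by Radziwiłł and Soundararajan [13] and by Heap and Soundararajan [8]. Its input is an asymptotic formula for the first moment, twisted by a short Dirichlet polynomial. For the family of all elliptic curves over $\mathbb Q$ no such formula is known, because the root number is governed by the Möbius function of the discriminant. In this paper we obtain lower bounds of the predicted order in this family without evaluating any moment of the central values or derivatives.

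Let $\mathcal E(X)$ be the set of elliptic curves $E_{a,b}:y^2=x^3+ax+b$, where $a,b$ are integers with $\max(4|a|^3,27b^2)\le X$, and no prime $p$ satisfies both $p^4\mid a$ and $p^6\mid b$. There are $\asymp X^{5/6}$ such curves. Write $L(s,E)=\sum\lambda(n)n^{-s}$, normalized so that $|\lambda(p)|\le 2$. By the modularity theorem,
$$\Lambda(s,E):=\Big(\frac{\sqrt{N_E}}{2\pi}\Big)^s\Gamma(s+\tfrac12)L(s,E)=w_E\Lambda(1-s,E)$$
is entire, where $N_E$ is the conductor and $w_E=\pm1$. If $w_E=1$ then
$$L'(\tfrac12,E)=-\Big(\log\frac{\sqrt{N_E}}{2\pi}-\gamma\Big)L(\tfrac12,E),\tag{1.1}$$
where $\gamma$ is Euler's constant. Thus $L'(\frac12,E)$ measures the leading term in the Birch and Swinnerton-Dyer conjecture both in rank zero and in rank one.

The family is expected to be orthogonal. Young [21] conjectured that $L(\frac12,E)^k$ has mean value $\asymp(\log X)^{k(k-1)/2}$. By (1.1) for even curves, and by the random matrix model of Snaith [18] for odd curves, one then expects
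$$\sum_{E\in\mathcal E(X)}|L'(\tfrac12,E)|^k\sim C(k)X^{5/6}(\log X)^{k(k+1)/2}.$$
Young [20] studied the first moment, but his conclusions are conditional, in particular on a hypothesis about root numbers. Bhargava and Shankar [1] and Bhargava, Skinner and Zhang [2] showed by algebraic methods that many of these values are non-zero, but such methods do not give their size. To our knowledge, a lower bound of the predicted order was not known for any $k>0$.

**Theorem 1.** *For every real number $k\ge1$ and all large $X$ we have*
$$\sum_{E\in\mathcal E(X)}|L'(\tfrac12,E)|^k\gg_k X^{5/6}(\log X)^{k(k+1)/2}.$$

The theorem is unconditional, and its proof uses nothing about the distribution of $w_E$. We write a linear combination of $L(\frac12,E)$ and $L'(\frac12,E)$ as $A+w_EB$, where $A$ is a long Dirichlet polynomial and $B$ a shorter one. As in Levinson's method [12], the derivative makes the two sides unequal. We choose the combination so that $A$ correlates with a test polynomial more strongly than $B$ can, whatever the signs $w_E$ may be. This requires mean values slightly beyond the length $X^{2/3}$. To obtain them we build on the Poisson summation of Brumer [3] and Heath-Brown [9], and on Young's use of reciprocity and multiplicative characters [19, 20]. The unbalanced approximate functional equation also appears in [20].

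Theorem 1 shows that, for each $k$ and each large $X$, the predicted lower bound holds for the even curves or for the odd curves. We are not able to show that it holds for both. For the central values themselves we fall short of the exponent $k(k-1)/2$, but we can show that the exponent grows quadratically.

**Theorem 2.** *There are absolute constants $c>0$ and $k_0$ such that, for every real $k\ge k_0$ and all large $X$,*
$$\sum_{E\in\mathcal E(X)}L(\tfrac12,E)^k\gg_k X^{5/6}(\log X)^{ck^2}.$$

Here we remove the root number by comparing boundedly many quadratic twists of each curve. The single twist by $-1$ was used for a related purpose in [1]. Our method says nothing about lower bounds for $k<1$.

## 2. Proof of Theorem 1

Throughout, $\delta$ is a small constant, $J$ is an integer large in terms of $\delta$, and $\eta$ is small in terms of both. These three constants are absolute. We then take $j_0$ and $p_0$ large in terms of $k$, and let $X\to\infty$. The letter $\epsilon$ denotes a positive quantity, varying from line to line, which can be made arbitrarily small by enlarging $p_0$.

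Let $\mathcal A$ be the set of integer pairs $(a,b)$ with $p\,\|\,a$ and $p^2\mid b$ for all $p\le p_0$. It is a union of residue classes modulo $Q=\prod_{p\le p_0}p^2$, of density $\mathfrak d$ say. Let $\mathcal A^*$ consist of the pairs in $\mathcal A$ for which no prime satisfies $p^4\mid a$ and $p^6\mid b$. Put $\Delta=4a^3+27b^2$, and define
$$\lambda(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\Big(\frac{x^3+ax+b}{p}\Big),\qquad L(s)=\prod_{p>p_0}\Big(1-\frac{\lambda(p)}{p^s}+\frac{\mathbf 1_{p\nmid\Delta}}{p^{2s}}\Big)^{-1}=\sum_n\frac{\lambda(n)}{n^s}.$$
For $(a,b)\in\mathcal A^*$ the equation of $E=E_{a,b}$ is minimal and has additive reduction at every $p\le p_0$. Hence $L(s)=L(s,E)$ for these pairs.

Fix a smooth $\Phi\ge0$, supported in $[\frac1{10},\frac16]$ and of integral $1$. Write
$$\langle G\rangle=\frac1{\mathfrak dX^{5/6}}\sum_{(a,b)\in\mathcal A}G(a,b)\,\Phi\Big(\frac a{X^{1/3}}\Big)\Phi\Big(\frac b{X^{1/2}}\Big),$$
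and let $\langle G\rangle^*$ be the same sum restricted to $\mathcal A^*$. The curves occurring in $\langle G\rangle^*$ lie in $\mathcal E(X)$. They satisfy $\Delta\asymp X$ and $1\le N_E/4\pi^2\le X$.

Our weights are truncated exponentials, as in Harper [7] and Radziwiłł and Soundararajan [14]. Let $e_n(x)=\sum_{i\le n}x^i/i!$. This is positive when $n$ is even, and
$$|e_n(x)-e^x|\le2^{-n}e^{2|x|}.\tag{2.1}$$
Put $y=X^\eta$, $y_0=y^{e^{-j_0}}$ and $n_j=2^jJ$. For $j\ge1$ let $I_j$ be the set of primes $p>p_0$ in $(y^{e^{-j}},y^{e^{1-j}}]$, so that $\sum_{p\in I_j}1/p\le2$. Call a real sequence $z=(z_p)$ *tame* if $|z_p|\le k$ for $p\le y_0$ and $|z_p|\le1$ for $p>y_0$. For such $z$ set
$$P_j(z)=\sum_{p\in I_j}\frac{z_p\lambda(p)}{\sqrt p},\qquad W(z)=\prod_je_{n_j}(P_j(z))>0.$$
In this section $W=W(z)$, where $z_p=k-1$ for $p\le y_0$ and $z_p=0$ otherwise.

We shall work with
$$Z=\frac45L(\tfrac12,E)+\frac{L'(\frac12,E)-2\gamma L(\frac12,E)}{\log X}.$$
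It is known that $L(\frac12,E)\ge0$ (see Guo [6]), and that $L'(\frac12,E)\ge0$ when $w_E=-1$ (Gross and Zagier [5]). By (1.1) it follows that $Z\ge0$, and that $Z\ll|L'(\frac12,E)|/\log X$ when $N_E>X^{1/100}$. Put
$$S_1=\langle WZ\,\mathbf 1_{N_E>X^{1/100}}\rangle^*,\qquad S_2=\langle W^{k/(k-1)}\rangle.$$
When $k=1$ we have $W=1$ and take $S_2=1$. By Hölder's inequality,
$$\sum_{E\in\mathcal E(X)}|L'(\tfrac12,E)|^k\gg_k X^{5/6}(\log X)^k\frac{S_1^k}{S_2^{k-1}}.$$
It is therefore enough to prove that
$$S_1\gg_k(\log X)^{(k^2-1)/2},\qquad S_2\ll_k(\log X)^{k^2/2}.\tag{2.2}$$

For both bounds we need an orthogonality relation. By a *polynomial of length $N$* we mean a function of $(a,b)$ of the form
$$\sum_{uv^2\le N}\frac{c(u,v)}{v\sqrt u}\,\mathbf 1_{(v,\Delta)=1}\prod_{p^i\|u}\lambda(p)^i.$$
Here $u$ and $v$ are composed of primes exceeding $p_0$, and the numbers $c(u,v)$ satisfy $|c(u,v)|\le C^{1+\Omega(uv)}$, with $C$ depending only on $k$. In particular $2^{\Omega(u)}c(u,v)\ll X^\epsilon$ when $N\le X$. Lengths multiply under products. The weight $W(z)$ is a polynomial of length $y^{8J}$, and we take $\eta$ so small that $y^{8J}\le X^{0.0001}$.

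A *test function* is a smooth function $\phi$ supported in $[-1,1]$, each of whose derivatives is bounded by an absolute constant. With $\widetilde\phi(\omega)=\int\phi(u)e^{\omega u}\,du$ we put
$$L[\phi]=\sum_n\frac{\lambda(n)}{\sqrt n}\,\phi\Big(\frac{\log n}{\log X}\Big)=\frac1{2\pi i}\int_{(1)}L\Big(\frac12+\frac\omega{\log X}\Big)\widetilde\phi(\omega)\,d\omega.\tag{2.3}$$
This is a polynomial of length $X^\theta$ if $\phi$ vanishes beyond $\theta$. Only the values of $\phi$ on $[0,\infty)$ matter, so we shall cut functions off on the left without comment.

Let $\mathbb E$ denote expectation when $(a,b)$ is distributed according to Haar measure on $\prod_{p>p_0}\mathbb Z_p^2$. Let $\mathbb E^*$ denote the same integral, restricted to pairs for which no $p$ satisfies $p^4\mid a$ and $p^6\mid b$.

**Lemma 2.1.** (i) *Let $G$ be a polynomial of length $X^{0.666}$, or a product of two polynomials of length $X^{0.365}$. Then*
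$$\langle G\rangle=\mathbb EG+O(X^{-1/2000}).$$
*Suppose further that $\sigma$ is a bounded function of $(a,b)$ modulo $Q$, with mean zero on $\mathcal A$, and that $\sigma(t^2a,t^3b)=\sigma(a,b)$ for $(t,Q)=1$. Then $\langle\sigma G\rangle\ll X^{-1/2000}$.*

(ii) *Let $G=G_1L[\phi]$, where $G_1$ is a polynomial of length $X^{0.017}$ and the test function $\phi$ vanishes beyond $0.649$. Then*
$$\langle G\rangle^*=\mathbb E^*G+O(X^{-1/2000}).$$
*The implied constants may depend on $k$ and $p_0$.*

*Proof.* For $X^{0.7}\le Y\le X$ let $\langle G\rangle_Y$ be the average with $Y$ in place of $X$. We shall show that if $G$ has length $N\le X$ then
$$\langle G\rangle_Y-\mathbb EG\ll X^\epsilon\Big(\frac N{Y^{2/3}}+\frac{N^{3/2}}{Y^{7/6}}+\frac{N^{1/4}}{Y^{5/24}}+\frac{N^{5/8}}{Y^{7/12}}+\frac{N^{1/2}}{Y^{1/2}}\Big).\tag{2.4}$$
We shall also show that if $G$ is a product of two polynomials of length $N^{1/2}$ then, for any $S\ge1$, the first term in (2.4) may be replaced by
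$$\frac N{S^{1/4}Y^{2/3}}+\frac{S^{1/4}N^{5/4}}Y+\frac{N^2}{Y^{3/2}}.\tag{2.5}$$
The same bounds will hold for $\langle\sigma G\rangle_Y$. Part (i) follows on taking $Y=X$ and $S=X^{0.3}$.

*Poisson summation.* Write $uv^2=sm$, with $s$ square-full, $m$ square-free and $(s,m)=1$. Fix $s$ and $v$; for each $s$ there are $O(X^\epsilon)$ choices of $v$. Put $q=Q\operatorname{rad}(s)\ll s^{1/2}$.

Multiplied by $\mathbf 1_{\mathcal A}$ (and by $\sigma$, if present), the corresponding terms of $G$ are multiples of $(sm)^{-1/2}\lambda(m)\xi(a,b)$. Here $\xi\ll X^\epsilon$ is independent of $m$ and has period $q$. Moreover
$$\xi(t^2a,t^3b)=\chi(t)\xi(a,b)\qquad\text{for }(t,q)=1,$$
where $\chi$ is a real character modulo $q$. Hence $\widehat\xi(h,l)=q^{-2}\sum_{a,b\bmod q}\xi(a,b)e((ah+bl)/q)$ satisfies
$$\widehat\xi(h,l)=\chi(t)\widehat\xi(t^2h,t^3l).\tag{2.6}$$

Let $\varepsilon_m=1$ or $i$ according as $m\equiv1$ or $3\pmod 4$. Summing first over $b$ and then over $a$ gives
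$$\frac1{m^2}\sum_{a,b\bmod m}\lambda(m)e\Big(\frac{ah+bl}m\Big)=\frac{\mu(m)\varepsilon_m}m\Big(\frac lm\Big)e\Big(-\frac{h^3\bar l^{\,2}}m\Big).$$
We apply Poisson summation in $a$ and $b$ modulo $mq$, and then the reciprocity law for $\overline{ql^2}/m$. The terms with $m\asymp M$, where $M\le N/s$, contribute $s^{-1/2}$ times
$$\sum_{m\asymp M}\frac{\gamma_m}{m^{3/2}}\sum_{h,l}\Big(\frac lm\Big)\widehat\Phi\Big(\frac{hY^{1/3}}{mq}\Big)\widehat\Phi\Big(\frac{lY^{1/2}}{mq}\Big)\widehat\xi(\bar mh,\bar ml)\,e\Big(\frac{\bar mh^3}{ql^2}\Big)e\Big(-\frac{h^3}{mql^2}\Big).\tag{2.7}$$
Here $\gamma_m\ll X^\epsilon$ is $\mathfrak d^{-1}\mu(m)\varepsilon_m(\frac qm)$ times the coefficient in $G$. Up to a negligible error we may assume that
$$|h|\le H:=X^\epsilon MqY^{-1/3},\qquad|l|\le K:=X^\epsilon MqY^{-1/2}.$$

If $l=0$ then $m=1$. Since $\mathbb E\lambda(p)=0$, the terms $h=l=0$ add up to $\mathbb EG$, or to zero when $\sigma$ is present. By (2.6) and Parseval's identity, $\widehat\xi(h,0)\ll X^\epsilon((q,h)/q)^{1/2}$. Estimating the terms with $h=0$ trivially, we find that the remaining terms of (2.7) with $hl=0$ contribute
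$$\ll X^\epsilon\big(q^{1/2}Y^{-1/3}+qM^{1/2}Y^{-1/2}\big).\tag{2.8}$$

*Expansion in characters.* Now let $hl\ne0$. Write $h=h_0h_1$, where $h_1>0$ is coprime to $ql$ and every prime factor of $h_0$ divides $ql$. For each $l$ there are $O(X^\epsilon)$ choices of $h_0$. By (2.6) with $t=h_1$,
$$\widehat\xi(\bar mh,\bar ml)\,e\Big(\frac{\bar mh^3}{ql^2}\Big)=\chi(h_1)U(\bar mh_1^3),\qquad U(x)=\frac1{q^2}\sum_{a,b\bmod q}\xi(a,b)\,e\Big(\frac{xn_{a,b}}r\Big),$$
where
$$g=(l^2,h_0^3),\qquad r=\frac{ql^2}g,\qquad n_{a,b}=\frac{h_0^3+l^2(ah_0+bl)}g.$$

Expand $U=\sum_{\psi\bmod r}c_\psi\psi$ on the units modulo $r$. By the bound for Gauss sums, the mean of $\bar\psi(x)e(xn/r)$ over these units is $\ll X^\epsilon((r,n)/r)^{1/2}$. Since $n_{a,b}$ is coprime to $l^2/g$, we have $(r,n_{a,b})=(q,n_{a,b})$. A divisor $d$ of $q$ divides $n_{a,b}$ for a proportion at most $(d,l^3)/d$ of the residues $b$. Therefore
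$$c_\psi\ll X^\epsilon\big((q,l)/r\big)^{1/2}.$$

Insert a smooth dyadic weight $\rho(|h|/H_1)$, with $H_1\ll H$, and separate the variables in the two factors $\widehat\Phi$ by Mellin inversion. This twists $m$, $h$ and $l$ by powers whose exponents have real part $O(\epsilon)$ and imaginary part $O(X^\epsilon)$. These twists affect none of the estimates below, and we suppress them.

Put $T=1+H_1^3/(Mql^2)$. In the relevant range of $x=|h|^3/(mql^2)$ we may write $e(\pm x)=\int\varpi(t)x^{it}\,dt$. Here $\varpi(t)\ll T^{-1/2}$ by the second derivative test, and $\varpi(t)$ is negligible for $|t|>X^\epsilon T$. Thus given values of $l$, $h_0$ and $H_1$ contribute to (2.7)
$$\ll\frac{X^\epsilon}{M^{3/2}}\Big(\frac{(q,l)}{rT}\Big)^{1/2}\sum_{\psi\bmod r}\int_{|t|\le X^\epsilon T}|\mathcal H(\psi,t)\,\mathcal G(\psi,t)|\,dt,\tag{2.9}$$
where
$$\mathcal H=\sum_{(h_1,ql)=1}\chi\psi^3(h_1)h_1^{3it}\rho\Big(\frac{|h_0|h_1}{H_1}\Big),\qquad\mathcal G=\sum_{m\asymp M}\gamma_m\Big(\frac Mm\Big)^{3/2}\Big(\frac lm\Big)\bar\psi(m)m^{-it}.$$
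Note that $rT\ll X^\epsilon qK^2$.

Write $\mathcal H$ as a Mellin integral of a Dirichlet $L$-function, and move to the imaginary axis. By the functional equation, $\mathcal H=\mathcal H_0+\mathcal H_1$ with
$$\mathcal H_1\ll X^\epsilon(rT)^{1/2}.\tag{2.10}$$
The polar term $\mathcal H_0$ occurs only when $\chi\psi^3$ is principal, which holds for $O(X^\epsilon)$ characters $\psi$. It is $\ll X^\epsilon H_1/|h_0|$, and it is negligible unless $|t|\le X^\epsilon$.

*The terms $\mathcal H_1$.* We use Gallagher's inequality [10], valid for $T\ge1$:
$$\sum_{\psi\bmod r}\int_{-T}^T\Big|\sum_{n\le x}a_n\psi(n)n^{it}\Big|^2dt\ll(rT+x)\sum_{n\le x}|a_n|^2.$$
We have $\sum_\psi\int|\mathcal H_1|^2\ll X^\epsilon rTH$. Indeed, this follows from (2.10) if $rT\le H$, and otherwise from Gallagher's inequality and the bound for $\mathcal H_0$. Apply Cauchy's inequality in (2.9) and sum over $l$, $h_0$ and $H_1$. The terms $\mathcal H_1$ contribute
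$$\ll X^\epsilon\frac{KH^{1/2}}M(qK^2+M)^{1/2}\ll X^\epsilon\Big(\frac{q^{3/2}M}{Y^{2/3}}+\frac{q^3M^{3/2}}{Y^{7/6}}\Big).\tag{2.11}$$

Suppose now that $G$ is a product of two polynomials of length $N^{1/2}$, with variables $u_1,v_1$ and $u_2,v_2$. At a cost of $X^\epsilon$ we fix $v_1$, $v_2$, and the parts of $u_1$ and $u_2$ composed of primes dividing $s$. We split the remaining parts $m_1,m_2$ into classes modulo $4$ and into ranges $m_i\asymp M_i\le N^{1/2}$, with $M=M_1M_2$.

Detect the condition $(m_1,m_2)=1$ by Möbius inversion. Then $\mathcal G$ becomes a sum over $d$ of products of two Dirichlet polynomials, of lengths $O(M_1/d)$ and $O(M_2/d)$. Hence
$$\sum_\psi\int|\mathcal G|\ll X^\epsilon\big(M(rT+M_1)(rT+M_2)\big)^{1/2}.$$
Using (2.10), we may in this case replace (2.11) by
$$X^\epsilon\Big(\frac{q^4M^2}{Y^{3/2}}+\frac{q^{5/2}MN^{1/4}}Y+\frac{qM^{1/2}}{Y^{1/2}}\Big).\tag{2.12}$$

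*The terms $\mathcal H_0$.* We have $H_1T^{-1/2}\le(Mql^2)^{1/3}$. Checking one prime at a time, we also have $g/h_0^2\le|l|/\operatorname{rad}(l)$. So these terms contribute
$$\ll\frac{X^\epsilon}{M^{7/6}q^{1/6}}\max_t\sum_{l,h_0,\psi}\Big(\frac{|l|^{1/3}(q,l)}{\operatorname{rad}(l)}\Big)^{1/2}|\mathcal G(\psi,t)|,$$
where $\chi\psi^3$ is principal. By Rankin's trick, $\sum_{l\le K}(q,l)/\operatorname{rad}(l)\ll X^\epsilon$.

The characters $(\frac l\cdot)\bar\psi$ have order dividing $6$. The quotient of two of them is therefore a character modulo $72\operatorname{rad}(qll')$. On cubing, we see that it can be principal only if $ll'$ is a square. For given $l$ this happens for $O(K^{1/2})$ values of $l'$. By duality and the Pólya–Vinogradov inequality,
$$\sum_{l,h_0,\psi}|\mathcal G(\psi,t)|^2\ll X^\epsilon M\big(K^{1/2}M+q^{1/2}K^2\big).$$
Cauchy's inequality now shows that the terms $\mathcal H_0$ contribute
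$$\ll X^\epsilon\Big(\frac{(qM)^{1/4}}{Y^{5/24}}+\frac{q^{5/4}M^{1/2}}{Y^{7/12}}\Big).\tag{2.13}$$

We multiply (2.8), (2.11) and (2.13) by $s^{-1/2}$, insert $q\ll s^{1/2}$ and $M\le N/s$, and sum over the square-full $s\le N$. There are $O(x^{1/2})$ square-full numbers up to $x$, and (2.4) follows. Using (2.12) for $s\le S$ and (2.11) for $s>S$ gives (2.5).

*Part* (ii). We detect $\mathcal A^*$ by $\sum_{c^4\mid a,\,c^6\mid b}\mu(c)$. Here $(c,Q)=1$, and $(a,b)=(c^4a',c^6b')$ with $(a',b')\in\mathcal A$. As a function of $(a',b')$, the polynomial $G$ becomes the polynomial $G^{(c)}$ obtained by deleting the terms with $(uv,c)>1$. Thus
$$\langle G\rangle^*=\sum_{(c,Q)=1}\frac{\mu(c)}{c^{10}}\langle G^{(c)}\rangle_{X/c^{12}},\qquad\mathbb E^*G=\sum_{(c,Q)=1}\frac{\mu(c)}{c^{10}}\mathbb EG^{(c)}.$$

For $c\le X^{1/40}$ we use (2.4) with $N=X^{0.666}$. Its second term contributes $\ll X^{1/8-1/6+\epsilon}$ in total. The others give convergent sums over $c$, and contribute $\ll X^{-1/1500+\epsilon}$.

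For $c>X^{1/40}$ we use the trivial bounds $\mathbb EG^{(c)}\ll X^\epsilon$ and $G_1\ll X^{0.009}$. Apart from Euler factors at primes dividing $\Delta$, the function $L(s)$ is the $L$-function of a curve of conductor $\ll X/c^{12}$. Hence $L[\phi]\ll X^{1/4+\epsilon}c^{-3}$, by (2.3) and the convexity bound. These values of $c$ contribute $\ll X^{0.259-0.3+\epsilon}$, which is acceptable. ∎

We can now bound $S_2$. Fix $\kappa>1$ and let $n$ be even. For all real $x$,
$$e_n(x)^\kappa\le\big(1+O_\kappa(0.7^n)\big)e_n(\kappa x)+(12\kappa x/n)^{n\lceil\kappa\rceil}.$$
For $|x|\le n/(10\kappa)$ this follows from (2.1). For larger $|x|$ it follows from the bound $e_n(x)\le(10\kappa|x|/n)^ne^{n/10}$. (Compare [8].)

Let $z$ be tame and supported on $p\le y_0$, and let $\kappa$ depend only on $k$. Applying the inequality to each factor of $W(z)$, we majorize $W(z)^\kappa$ by a polynomial. Its length is at most $X^{1/2}$ if $j_0$ is large, so Lemma 2.1 applies.

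Under $\mathbb E$ the $\lambda(p)$ are independent, symmetric and bounded by $2$, and $\mathbb E\lambda(p)^2=1-1/p$. By Hoeffding's inequality, $\mathbb EP_j(z)^{2m}\le(C_km)^m$. The $j$-th factor of the majorant therefore has expectation $(1+O_k(0.7^{n_j}))\mathbb Ee^{\kappa P_j(z)}$. We conclude that
$$\langle W(z)^\kappa\rangle\ll_k\exp\Big(\frac{\kappa^2}2\sum_{p_0<p\le y_0}\frac{z_p^2}p\Big).\tag{2.14}$$
Taking $\kappa=k/(k-1)$ gives the bound for $S_2$ in (2.2).

For $S_1$ we need an unbalanced approximate functional equation. Fix a smooth function $\varrho:\mathbb R\to[0,1]$, equal to $1$ for $u\le0.647$ and to $0$ for $u\ge0.648$. Define $\tau=\tau_E\in[0,1]$ by $N_E/4\pi^2=X^{1-\tau}$.

**Lemma 2.2.** *Fix $\ell(u)=\alpha-\beta u$. Put $\phi=\ell\varrho$ and $V(u)=(\ell-\phi)(1-u)$, so that $V$ vanishes beyond $0.353$. There are test functions $\phi_X$, independent of $E$, which vanish beyond $0.649$ and tend uniformly to $\phi$ on $[0,1]$, such that*
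$$\alpha L(\tfrac12,E)+\beta\,\frac{L'(\frac12,E)-2\gamma L(\frac12,E)}{\log X}=L[\phi_X]+w_EL[V(\cdot+\tau)]+O(X^{-10}).$$

*Proof.* The transform $\widetilde\phi(\omega)$ is defined at first for $\operatorname{Re}\omega>0$. It continues meromorphically, with a single pole at $0$ of principal part $\alpha/\omega+\beta/\omega^2$. It decays rapidly in vertical strips, and for $\operatorname{Re}\omega<0$ it is the transform of $\phi-\ell$.

Put $\mathfrak g(s)=\Gamma(1+s)/\Gamma(1-s)$, so that $\mathfrak g'(0)=-2\gamma$. The functional equation reads
$$\mathfrak g(s)L(\tfrac12+s,E)=w_EX^{-(1-\tau)s}L(\tfrac12-s,E).$$
Take $s=\omega/\log X$, multiply by $\widetilde\phi(\omega)$, and integrate along $\operatorname{Re}s=1$. Moving the line to $\operatorname{Re}s=-1$ gives the stated identity, without an error term, with
$$\phi_X(u)=\frac1{2\pi i}\int_{(1)}\mathfrak g\Big(\frac\omega{\log X}\Big)\widetilde\phi(\omega)e^{-\omega u}\,d\omega.$$

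As $X\to\infty$ this tends to $\phi$ locally uniformly, together with all its derivatives. Moving the line to the right shows that $\phi_X(u)\ll_jX^{-j(u-0.648)}$ for every $j\ge1$. We may therefore multiply $\phi_X$ by a fixed cutoff vanishing beyond $0.649$, at a cost of $O(X^{-10})$. ∎

Next we compute the expectations that arise from Lemma 2.1.

**Lemma 2.3.** *Let $\Pi$ be a product of at most five weights $W(z^{(i)})$, with each $z^{(i)}$ tame, and put $z=\sum_iz^{(i)}$. Let $\phi_1,\dots,\phi_r$ be test functions, where $0\le r\le4$. Put*
$$\mathcal M_r(z)=\exp\Big(\sum_{p_0<p\le y}\frac{(z_p+r)^2-r}{2p}\Big).$$
*Then*
$$\mathbb E\big(\Pi\,L[\phi_1]\cdots L[\phi_r]\big)\ll\eta^{-6}\mathcal M_r(z),$$
*and*
$$\mathbb E\big(\Pi\,L[\phi_1]L[\phi_2]\big)=\frac{\mathcal M_2(z)}{e^\gamma\eta}\Big(\int_0^\infty\phi_1(u)\phi_2(u)\,du+O(\delta)\Big).$$
*The implied constants are absolute, and the same statements hold for $\mathbb E^*$.*

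*Proof.* Formula (2.3) remains true if $L$ is replaced by its Euler product over $p\le P$, for any $P\ge X$. We use this form, take expectations, and then let $P\to\infty$. Write $s_i=\omega_i/\log X$, with $\operatorname{Re}\omega_i=1$.

We have $\mathbb E\lambda(p)=0$, $\mathbb E\lambda(p)^2=1+O(1/p)$ and $\mathbb E\lambda(p^2)\ll1/p$. So the Euler factors $L_p$ satisfy
$$\mathbb E\Big(e^{z_p\lambda(p)/\sqrt p}\prod_iL_p(\tfrac12+s_i)\Big)=\exp\Big(\frac1p\Big(\frac{z_p^2}2+z_p\sum_ip^{-s_i}+\sum_{i<i'}p^{-s_i-s_{i'}}\Big)+O_k(p^{-3/2})\Big),$$
where we take $z_p=0$ for $p>y$. Imposing minimality at $p$ changes only the error term.

Consider the factor of the expectation that comes from the primes in $I_j$. By (2.1) and Hoeffding's inequality, replacing the truncated exponentials by true exponentials changes it by $O(C_j2^{-n_j})$. By the last display, its modulus is then at least $1/C_j$. Here $C_j$ is absolute for $j\le j_0$, and depends only on $k$ for $j>j_0$. As $J$ and $j_0$ are large, these replacements together cost a factor $1+O(\delta)$.

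Since $p_0$ is large, Mertens' theorem now gives, uniformly in the $\omega_i$,
$$\mathbb E\Big(\Pi\prod_iL(\tfrac12+s_i)\Big)=(1+O(\delta))\,\mathcal M_r(z)\prod_ie^{R(\omega_i)}\prod_{i<i'}\frac{\zeta(1+s_i+s_{i'})}{e^\gamma\eta\log X},$$
where
$$R(\omega)=\sum_{p_0<p\le y}\frac{z_p(p^{-\omega/\log X}-1)}p\ll\log(1+\eta|\omega|)+k\log(1+\eta e^{-j_0}|\omega|).$$

The $\widetilde\phi_i$ decay rapidly. Taking first $\eta$ small, and then $j_0$ large in terms of $k$, we obtain $\int_{(1)}|(e^{R}-1)\widetilde\phi_i|\,|d\omega|\le\delta$. Since $|\zeta(1+s_i+s_{i'})|\le\log X$, the upper bound follows.

For the asymptotic formula, note that $\zeta(1+s_1+s_2)/\log X\to1/(\omega_1+\omega_2)$ as $X\to\infty$. It remains to use
$$\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}\frac{\widetilde\phi_1(\omega_1)\widetilde\phi_2(\omega_2)}{\omega_1+\omega_2}\,d\omega_1\,d\omega_2=\int_0^\infty\phi_1(u)\phi_2(u)\,du.\qquad∎$$

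Lastly we need to know that $\tau$ is nearly always small. Since $N_E\ge\operatorname{rad}(\Delta)$, we have $X^\tau\ll d^2$, where $d^2$ is the largest square dividing $\Delta$.

**Lemma 2.4.** *The number of pairs $0<a\le X^{1/3}$, $0<b\le X^{1/2}$ such that $d^2\mid\Delta$ for some $d>R$ is $\ll X^{5/6}(R^{-1/3}+X^{-1/30})$.*

*Proof.* Given $a$ and $d$, the congruence $27b^2\equiv-4a^3\pmod{d^2}$ has $\ll d^\epsilon(d,a^2)$ solutions. Also $\sum_{a\le X^{1/3}}(d,a^2)\ll d^{1/2+\epsilon}X^{1/3}$. So the values $R<d\le X^{3/10}$ account for
$$\ll\sum_{R<d\le X^{3/10}}d^{1/2+\epsilon}X^{1/3}\Big(\frac{X^{1/2}}{d^2}+1\Big)\ll X^{5/6}R^{-1/3}+X^{4/5}$$
pairs. For larger $d$ we have $jd^2-27b^2=4a^3$ with $j\ll X^{2/5}$. Given $a$ and $j$, this binary quadratic equation has $O(X^\epsilon)$ solutions with $b,d\ll X$. This accounts for $O(X^{11/15+\epsilon})$ pairs. ∎

We return to $S_1$. Apply Lemma 2.2 with $\ell(u)=\frac45-u$, and put
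$$A=L[\phi_X],\qquad B=L[V],\qquad\mathcal B=\Big(\int_0^1L[V'(\cdot+v)]^2\,dv\Big)^{1/2}.$$
By Cauchy's inequality, $|L[V(\cdot+\tau)]-B|\le\tau^{1/2}\mathcal B$. Hence
$$|Z-A|\le|B|+\tau^{1/2}\mathcal B+O(X^{-10}).\tag{2.15}$$
The root number no longer appears.

Fix a test function $f$ with $0\le f\le1$, equal to $1$ on $[0,0.007]$ and vanishing beyond $0.008$. Put $F=L[f]$, and let $W_-$ be the weight attached to the constant sequence $-1$. Write
$$\mathcal L=\exp\Big(\sum_{p_0<p\le y}\frac1p\Big)\asymp_k\log X,\qquad\mathcal K=\exp\Big(\sum_{p_0<p\le y}\frac{(z_p+1)^2}{2p}\Big)\asymp_k(\log X)^{k^2/2}.$$
For the product $WW_-^{r-1}$, the quantity $\mathcal M_r$ of Lemma 2.3 equals $\mathcal K\mathcal L^{-r/2}$.

By (2.15) and Cauchy's inequality, up to a negligible error,
$$\langle WW_-FZ\rangle^*\ge\langle WW_-FA\rangle^*-\big(\langle WW_-F^2\rangle\langle WW_-B^2\rangle\big)^{1/2}-\big(\langle\tau WW_-F^2\rangle^*\langle WW_-\mathcal B^2\rangle\big)^{1/2}.\tag{2.16}$$
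Lemma 2.1(ii) applies to the first average on the right. The bilinear case of Lemma 2.1(i) applies to the averages containing $B^2$ and $\mathcal B^2$.

By Lemma 2.4 with $R=\exp(\sqrt{\log X})$, we have $\tau\ll(\log X)^{-1/2}$ outside a proportion $O_k(R^{-1/3})$ of the pairs. On the exceptional pairs we use Cauchy's inequality and the bound $\langle(WW_-F^2)^2\rangle\ll(\log X)^{O_k(1)}$. Thus the last term of (2.16) is $o(\mathcal K/\mathcal L)$, and Lemma 2.3 gives
$$\langle WW_-FZ\rangle^*\ge\frac{\mathcal K}{e^\gamma\eta\mathcal L}\Big(\int_0^\infty f\phi-\Big(\int_0^\infty f^2\Big)^{1/2}\Big(\int_0^\infty V^2\Big)^{1/2}-O(\delta)\Big).$$

Put $I=\int_0^\infty f\ge0.007$. Then $\int_0^\infty f\phi\ge0.79\,I$ and $\int_0^\infty f^2\le I$, while
$$\int_0^\infty V^2\le\int_0^{0.353}(u-\tfrac15)^2\,du<0.0039<(0.75)^2I.$$
So the expression in the outer brackets is at least $0.04\,I-O(\delta)$. For small $\delta$ we obtain
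$$\langle WW_-FZ\rangle^*\gg\mathcal K\mathcal L^{-1}.\tag{2.17}$$

It remains to remove the factor $W_-F$. By (2.15) and the same two lemmas, again up to a negligible error,
$$\langle WW_-^2F^2Z\rangle^*\le\langle WW_-^2F^2A\rangle^*+\big(\langle WW_-^3F^4\rangle\langle WW_-(|B|+\mathcal B)^2\rangle\big)^{1/2}\ll\mathcal K\mathcal L^{-3/2}.$$
Since $WZ\ge0$, Cauchy's inequality and (2.17) give
$$\langle WZ\rangle^*\ge\frac{(\langle WW_-FZ\rangle^*)^2}{\langle WW_-^2F^2Z\rangle^*}\gg\mathcal K\mathcal L^{-1/2}\gg_k(\log X)^{(k^2-1)/2}.$$

By Lemma 2.4, the curves with $N_E\le X^{1/100}$ form a proportion $O_k(X^{-1/30})$ of the family. For them $WZ\ll X^{1/50}$ by the convexity bound, so they may be discarded. This proves the bound for $S_1$ in (2.2), and hence Theorem 1.

## 3. Proof of Theorem 2

We keep the notation of Section 2, but change the weight $W$. Let $\mathcal D$ consist of the first $D$ primes $d\equiv1\pmod{24}$, where $D$ is a large absolute constant. Assume that $k\ge12D$, and that $p_0$ exceeds every element of $\mathcal D$. Write $\chi_d=(\frac\cdot d)$. For $(a,b)\in\mathcal A^*$ let $E^d=E_{d^2a,d^3b}$ be the twist of $E=E_{a,b}$ by $d$. It lies in $\mathcal E(d^6X)$, and its coefficients are $\chi_d(n)\lambda(n)$.

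A subscript $d$ on $L[\phi]$ or $F$ will mean that $\lambda(n)$ has been replaced by $\chi_d(n)\lambda(n)$. Lemma 2.1 holds for these twisted sums, with the same proof. The $\lambda(p)$ are symmetric, so Lemma 2.3 holds for them with $z$ replaced by $\chi_dz$. Put
$$z_p=\frac kD\sum_{d\in\mathcal D}\chi_d(p)\quad(p\le y_0),\qquad z_p=0\quad(p>y_0),$$
and define
$$W=W(z),\qquad G_d=W(-\chi_d)^2F_d,\qquad\mathcal W=\exp\Big(\sum_{p_0<p\le y_0}\frac{z_p^2}{2p}\Big)\asymp_k(\log X)^{k^2/(2D)}.$$

We consider
$$S_1(d)=\langle WG_dL(\tfrac12,E^d)\rangle^*,\qquad S_2(d)=\langle WG_d^2\rangle,\qquad S_3=\langle W^{k/(k-2)}\rangle.$$
By Hölder's inequality,
$$S_1(d)\le\big(\langle L(\tfrac12,E^d)^k\rangle^*\big)^{1/k}S_2(d)^{1/2}S_3^{(k-2)/(2k)}.\tag{3.1}$$
We have $\sum_pz_p\chi_d(p)/p=(k/D)\log\log X+O_k(1)$. Hence Lemmas 2.1 and 2.3 and the bound (2.14) give
$$S_2(d)\ll_k(\log X)^{\frac{k^2}{2D}-\frac{2k}D+1},\qquad S_3\ll_k(\log X)^{\frac{k^4}{2D(k-2)^2}}.\tag{3.2}$$

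We shall show that $S_1(d)\gg\mathcal W/\mathcal L$ for at least one $d\in\mathcal D$. Although $w_E$ is unknown, the ratios $w_{E^d}/w_E$ can be computed. Let $\mathcal X$ be the set of pairs for which $p^2\mid\Delta$ for some $p>p_0$.

**Lemma 3.1.** *For $(a,b)\in\mathcal A^*$ the curves $E$ and $E^d$ have the same conductor. If also $(a,b)\notin\mathcal X$, then $w_{E^d}=\sigma_dw_E$, where $\sigma_d=\pm\chi_d(a/d)$ and the sign depends only on $d$ and $p_0$. Moreover*
$$\langle W\mathbf 1_{\mathcal X}\rangle\le\big(C_k/p_0+o(1)\big)\mathcal W,$$
*where $C_k$ does not depend on $p_0$.*

*Proof.* At $d$ both curves have additive, potentially good reduction, and their discriminants have valuations $3$ and $9$. Both therefore have conductor exponent $2$, and by Rohrlich's formula [15] both have local root number $(\frac{-2}d)$. At every other prime the twist is unramified, and at infinity the local root numbers agree. So the conductors are equal, and $w_{E^d}=\chi_d(N_E/d^2)w_E$.

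Outside $\mathcal X$ we have, up to powers of $2$ and $3$,
$$\frac\Delta{d^3}=\frac{N_E}{d^2}\prod_{\substack{5\le p\le p_0\\p\ne d}}p.$$
Since $\chi_d(2)=\chi_d(3)=1$ and $\Delta/d^3\equiv4(a/d)^3\pmod d$, the formula for $\sigma_d$ follows.

Let $p_0<p\le X^{1/100}$. Each term of $W\mathbf 1_{p^2\mid\Delta}$ has period $\ll X^{0.03}$, so Poisson summation gives
$$\langle W\mathbf 1_{p^2\mid\Delta}\rangle=\mathbb E(W\mathbf 1_{p^2\mid\Delta})+O(X^{-1}).$$
The event $p^2\mid\Delta$ has probability $O(p^{-2})$. Conditioning on it affects at most one factor of $W$, and that factor still has expectation $O_k(1)$. Hence $\mathbb E(W\mathbf 1_{p^2\mid\Delta})\ll_k\mathcal W/p^2$. The primes $p>X^{1/100}$ contribute $o(1)$, by Lemma 2.4 and the bound $W\ll X^{0.0001}$. ∎

Apply Lemma 2.2 to $E^d$ with $\ell=1$, and define $A_d$, $B_d$ and $\mathcal B_d$ as in Section 2. By Lemmas 2.1 and 2.3,
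$$\langle WG_dA_d\rangle^*=\frac{\mathcal W}{e^\gamma\eta\mathcal L}\big(I+O(\delta)\big)\gg\frac{\mathcal W}{\mathcal L},\tag{3.3}$$
and
$$\langle W\rangle\ll\mathcal W,\qquad\langle WG_d^2(B_d^2+\mathcal B_d^2)\rangle\ll\frac{\mathcal W}{\mathcal L^2}.\tag{3.4}$$
For the last bound, note that $WG_dB_d$ has length at most $X^{0.362}$. Since $\eta$ is absolute, the implied constants in (3.3) and (3.4) depend on neither $k$ nor $D$.

By Lemmas 2.2 and 3.1, the sum $\sum_dS_1(d)$ differs from $\sum_d\langle WG_dA_d\rangle^*$ by at most
$$\Big\langle W\Big|\sum_{d\in\mathcal D}\sigma_dG_dB_d\Big|\Big\rangle+\sum_{d\in\mathcal D}\big\langle W|G_d|\big(2\cdot\mathbf 1_{\mathcal X}|B_d|+\tau^{1/2}\mathcal B_d\big)\big\rangle^*+O(X^{-1}).\tag{3.5}$$

For $d\ne d'$ the function $\sigma_d\sigma_{d'}$ has period $Q$ and mean zero on $\mathcal A$, and it is invariant under $(a,b)\mapsto(t^2a,t^3b)$. So by Lemma 2.1(i) the cross terms in $\langle W(\sum_d\sigma_dG_dB_d)^2\rangle$ are negligible. By Cauchy's inequality and (3.4), the first term of (3.5) is therefore $\ll D^{1/2}\mathcal W/\mathcal L$, with an absolute constant.

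We always have $\tau\le1$, and $\tau=o(1)$ outside $\mathcal X$. By Cauchy's inequality, Lemma 3.1 and (3.4), the second term of (3.5) is
$$\ll D\big(C_k/p_0+o(1)\big)^{1/2}\mathcal W/\mathcal L.$$

We now choose $D$ to be a sufficiently large absolute constant, and then take $p_0$ large in terms of $k$. By (3.3) we obtain $\sum_dS_1(d)\gg D\mathcal W/\mathcal L$. Thus for some $d\in\mathcal D$,
$$S_1(d)\gg_k(\log X)^{\frac{k^2}{2D}-1}.$$

Combining this with (3.1) and (3.2), we find that $\langle L(\frac12,E^d)^k\rangle^*\gg_k(\log X)^{k\vartheta}$, where
$$\vartheta=\frac kD-\frac{k^2}{2D(k-2)}-\frac32\ge\frac k{4D}-\frac32\ge\frac k{8D}.$$
The curves $E^d$ are distinct members of $\mathcal E(d^6X)$, the prime $d$ is bounded, and all central values are non-negative. Theorem 2 follows, with $c=1/(8D)$ and $k_0=12D$.
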